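\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
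\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{Goldbach's problem for quaternions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large Hurwitz quaternion is a sum of two Hurwitz primes of smaller norm. For primitive elements of any quaternion order over $\QQ$, we also obtain the expected asymptotic formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cO$ be the ring of Hurwitz quaternions
$$
\x=x_1+x_2\mathrm{i}+x_3\mathrm{j}+x_4\mathrm{k},
$$
whose coordinates lie either all in $\ZZ$ or all in $\ZZ+\frac12$. The norm of $\x$ is the integer $|\x|^2=x_1^2+\dots+x_4^2$. The irreducible elements of $\cO$ are those of prime norm, and we call them \emph{Hurwitz primes}. The binary Goldbach problem for $\cO$ asks whether every large $\z\in\cO$ is a sum of two Hurwitz primes that are smaller than $\z$.

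Goldbach's problem was studied in number fields by Mitsui \cite{mitsui}, and Holben and Jordan \cite{HJ} formulated a binary conjecture for $\ZZ[\mathrm{i}]$. The conjecture for quaternions is due to Knill \cite{knill}, who tested it numerically. He keeps the summands small by requiring all coordinates to be positive. Some such restriction is needed to retain the character of the problem. For example, Vaserstein \cite{vas} has shown by an algebraic argument that every $2\times2$ integer matrix is a sum of two with any prescribed determinant, if the entries are unrestricted.

Our first result solves the binary problem for $\cO$, with summands that are almost equal.

\begin{theorem}\label{t:goldbach}
Let $\ve>0$ and let $\z\in\cO$, with $|\z|$ sufficiently large in terms of $\ve$. Then there are Hurwitz primes $\pi,\pi'$ such that
$$
\z=\pi+\pi',\qquad |\pi-\tfrac12\z|\leq\ve|\z|.
$$
The number of such representations is $\gg_\ve |\z|^4(\log|\z|)^{-2}(\log\log|\z|)^{-1}$.
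\end{theorem}

No parity condition appears, because the residue field of $\cO$ at $2$ is $\FF_4$.

Unless $\z$ is divisible by a large rational integer, we can count the representations asymptotically. This part of the work applies to any non-singular quadratic form $Q\in\ZZ[x_1,\dots,x_4]$, definite or not. Put $\vartheta(m)=\log|m|$ if $|m|$ is prime and $\vartheta(m)=0$ otherwise. For $\z\in\ZZ^4$, the singular series is $\fS(\z)=\prod_p\sigma_p$, where
\begin{equation}\label{eq:sigma}
\sigma_p=\frac{\#\{\x\bmod p:\ p\nmid Q(\x)Q(\z-\x)\}}{p^2(p-1)^2}.
\end{equation}
We fix a norm $|\cdot|$ on $\RR^4$.

\begin{theorem}\label{t:asymptotic}
Let $Q$ be a non-singular integral quadratic form in four variables, let $w\in C_c^\infty(\RR^4)$ and let $B>0$. Let $\z\in\ZZ^4$ with $P=|\z|\geq3$, and suppose that $\gcd(z_1,\dots,z_4)\leq(\log P)^B$. Then
$$
\sum_{\x\in\ZZ^4}w\Big(\frac{\x}{P}\Big)\vartheta(Q(\x))\,\vartheta(Q(\z-\x))
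=\fS(\z)P^4\int_{\RR^4}w(\x)\dd\x+O\Big(\frac{P^4}{(\log P)^{B}}\Big).
$$
Moreover $\fS(\z)\gg1$, unless $\sigma_p=0$ for some prime $p$. The implied constants are independent of $\z$.
\end{theorem}

The closest earlier result known to us is due to Heath-Brown and Pierce \cite{HBP}. They show that a fixed non-singular pair of quadratic forms in at least five variables takes simultaneous prime values, subject to local conditions. In Theorem \ref{t:asymptotic} the two polynomials share their quadratic part, but there are only four variables and the linear coefficients are as large as the variables.

Four variables put the problem at the square-root barrier. For primitive $\z$ there are about $P^4$ vectors $\x$ and about $P^4$ possible values of the pair $(Q(\x),Q(\z-\x))$. In the circle method, two exponential sums over primes are paired against the kernel
\begin{equation}\label{eq:kernel}
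\sum_{\x\in\ZZ^4}w(\x/P)\,e\big(\alpha_1Q(\x)+\alpha_2Q(\z-\x)\big).
\end{equation}
This has typical size $P^2$, while the sums over primes have $L^2$-norm of order $P\sqrt{\log P}$. Taking absolute values therefore gives a bound that exceeds the main term.

The usual remedy in four variables is Kloosterman's method \cite{kloosterman}, which finds cancellation among the fractions $a/q$ with a common denominator. It has been made uniform in a linear phase by Magyar \cite{magyar}, and two-dimensional versions are developed in \cite{HBP} and by Li, Rydin Myerson and Vishe \cite{LMV}. Here, however, the sum over $a$ is weighted by exponential sums over primes, and we cannot evaluate these when $q$ is large. We get around this by treating \eqref{eq:kernel} as the kernel of an operator. For each $q$ the operator splits into $q\times q$ blocks, each of which is a short combination of matrices with entries
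$$
e_q\big(h(s)\,\bar{(r+s)}\big)\qquad(r,s\bmod q),
$$
for a quadratic polynomial $h$. The inner product of two columns is essentially a Kloosterman sum. Weil's bound then saves a power of $q$ in the operator norm, whatever the weights may be.

\begin{remark}\label{r:local}
When $Q$ is the determinant on $2\times2$ matrices, a direct count gives
$$
\sigma_p=1+\frac1p,\qquad \sigma_p=1-\frac1{p(p-1)},\qquad \sigma_p=1-\frac{2p-3}{p(p-1)^2},
$$
according as $\z$ has rank $0$, $1$ or $2$ modulo $p$. Thus every large primitive integer matrix is a sum of two smaller ones whose determinants are prime in absolute value. The same formulae hold for $\cO$ when $p$ is odd, since $\cO/p\cO\cong M_2(\FF_p)$. For $\cO$ we also have $\sigma_2=2$ or $3$, according as $|\z|^2$ is odd or even.
\end{remark}

\begin{remark}
If every coordinate of $\z$ exceeds $2\ve|\z|$, then the primes in Theorem~\ref{t:goldbach} have positive coordinates. When the coordinates of $\z$ are coprime integers, one can further require those of $\pi$ and $\pi'$ to lie in $\ZZ+\frac12$. This follows on comparing Theorem \ref{t:asymptotic} for $\cO$ and for its index $2$ suborder $\ZZ[\mathrm{i},\mathrm{j},\mathrm{k}]$, where $\sigma_2\in\{0,2\}$. We do not treat Knill's positivity condition for $\z$ with very unequal coordinates. If three of them are bounded, it asks for prime values of quadratic polynomials in one variable.

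The hypothesis on the greatest common divisor in Theorem \ref{t:asymptotic} reflects the range of the Siegel--Walfisz theorem, since the two primes are congruent modulo this divisor. For larger divisors we prove only the lower bound in Theorem \ref{t:goldbach}.
\end{remark}

\section{Preliminaries}

\subsection{Overview}

Both theorems come from a study of the bilinear form
$$
\Sigma(f,g)=\sum_{\x\in\ZZ^4}w(\x/P)f(Q(\x))\,g(Q(\z-\x)),
$$
for finitely supported $f,g:\ZZ\to\CC$. On the minor arcs we shall use nothing about the primes except that they have no small factors. The treatment of the major arcs depends on $\z$. If $\z$ is nearly primitive we can replace $\vartheta$ by a periodic model. Otherwise we use the Cauchy--Schwarz inequality to produce many pairs of primes in a common residue class.

\subsection{Notation}

Write $Q(\x)=\frac12\x\cdot A\x$, where $A$ is a symmetric integer matrix with determinant $\Delta\neq0$. Throughout we put
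$$
P=|\z|,\qquad L=\log P,\qquad n=Q(\z),\qquad A\z=d\bu,
$$
where $d\geq1$ and $\bu\in\ZZ^4$ is primitive. We may assume that $P$ is large. The integer $d$ is a multiple of $\gcd(z_1,\dots,z_4)$ and a divisor of $\Delta\gcd(z_1,\dots,z_4)$. We have
\begin{equation}\label{eq:expand}
Q(\z-\x)=Q(\x)-d\,\bu\cdot\x+n.
\end{equation}
The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector or the $\ell^2$-norm of a function. In particular $\|\bu\|\asymp P/d$.

We write $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$ and $\hat f(\alpha)=\sum_mf(m)e(-\alpha m)$. A bar denotes a multiplicative inverse, a starred sum runs over reduced residues, and $c_q(m)$ is the Ramanujan sum. Implied constants may depend on $Q,w,B,\ve$ and the norm $|\cdot|$, but on nothing else.

\subsection{The circle method}

Let
$$
T(\gamma,\bxi)=\sum_{\x\in\ZZ^4}w(\x/P)\,e(\gamma Q(\x)-\bxi\cdot\x).
$$
Fourier inversion and \eqref{eq:expand} give
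\begin{equation}\label{eq:circle}
\Sigma(f,g)=\int_0^1\int_0^1\hat f(\gamma-\alpha)\hat g(\alpha)e(\alpha n)\,T(\gamma,\alpha A\z)\dd\alpha\dd\gamma.
\end{equation}
We dissect only the variable $\gamma$, using the Farey fractions of order $\lfloor P\rfloor$ (see \cite[Ch.~20]{IK}). The arc about a reduced fraction $a/q$ consists of the points $a/q+\eta$ with
\begin{equation}\label{eq:farey}
-\frac1{qq'}\leq\eta<\frac1{qq''},
\end{equation}
where $q',q''$ are the integers in $(P,P+q]$ with $q'\equiv\bar a$ and $q''\equiv-\bar a$ modulo $q$. In particular $|\eta|\leq1/(qP)$.

For fixed $q$ and $\eta$, condition \eqref{eq:farey} says that $\bar a$ lies in an interval modulo $q$. As a function of $a$, its indicator can therefore be written as
\begin{equation}\label{eq:complete}
\sum_{k\bmod q}b_k(q,\eta)e_q(k\bar a),\qquad\text{with}\quad\sum_{k\bmod q}|b_k(q,\eta)|\ll\log2q.
\end{equation}

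For $2\leq R\leq P^{1/4}$, let $\fM$ be the set of points $a/q+\eta$ modulo $1$ with $q\leq R$, $(a,q)=1$ and $|\eta|\leq R/P^2$. Each of these intervals lies inside its Farey arc. We denote by $\Sigma_\fM(f,g)$ the contribution to \eqref{eq:circle} from $\gamma\in\fM$. The following estimate is the heart of the paper, and it holds for every value of $d$.

\begin{theorem}\label{t:minor}
Let $2\leq R\leq P^{1/4}$. Suppose that $f(m)=0$ whenever $m$ is divisible by a prime $p\leq P$. Then
$$
\Sigma(f,g)-\Sigma_\fM(f,g)\ll P^2R^{-1/5}\|f\|\,\|g\|.
$$
\end{theorem}

We shall analyse $T$ by Poisson summation. For $\bb\in\ZZ^4$ this yields
\begin{equation}\label{eq:poisson}
T\Big(\frac aq+\eta,\ \bxi+\frac{\bb}{q}\Big)=q^{-4}\sum_{\bc\in\ZZ^4}S_q(a,\bc-\bb)\,I\Big(\eta,\ \bxi+\frac{\bc}{q}\Big),
\end{equation}
where
\begin{align*}
S_q(a,\bc)&=\sum_{\x\bmod q}e_q(aQ(\x)+\bc\cdot\x),\\
I(\eta,\bxi)&=\int_{\RR^4}w(\x/P)\,e(\eta Q(\x)-\bxi\cdot\x)\dd\x.
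\end{align*}
The sums are studied in \S\ref{s:sums} and the integrals in \S\ref{s:integrals}. Theorem \ref{t:minor} is proved in \S\ref{s:minor}. We deduce Theorem \ref{t:asymptotic} in \S\ref{s:asymptotic} and Theorem \ref{t:goldbach} in \S\ref{s:hurwitz}.

\section{Matrices of Gauss sums}\label{s:sums}

Let $(a,q)=1$. On expanding the square we find that
\begin{equation}\label{eq:gauss}
|S_q(a,\bc)|^2\leq q^4\,\#\{\y\bmod q:\ A\y\equiv\mathbf 0\bmod q\}\leq|\Delta|q^4.
\end{equation}
For a prime $p\nmid2\Delta$ we may complete the square and diagonalise, obtaining
\begin{equation}\label{eq:gaussp}
S_p(a,\bc)=\Big(\frac\Delta p\Big)p^2e_p\big(-\bar a\,Q(A^{-1}\bc)\big).
\end{equation}
We also need Weil's bound, which states that
\begin{equation}\label{eq:weil}
\Big|\sumstar_{y\bmod p}e_p(ay+b\bar y)\Big|\leq2\sqrt p
\end{equation}
unless $p$ divides both $a$ and $b$.

\begin{lemma}\label{l:prime}
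Let $h\in\FF_p[X]$ have degree at most $2$, possibly with $h=0$. Let $\phi,\psi:\FF_p\to\CC$, with $\sum_r\phi(r)=0$. Then
$$
\sum_{\substack{r,s\in\FF_p\\ r+s\neq0}}\phi(r)\psi(s)\,e_p\big(h(s)\bar{(r+s)}\big)\ll p^{3/4}\|\phi\|\,\|\psi\|.
$$
\end{lemma}

\begin{proof}
If $h=0$ then the sum equals $-\sum_s\phi(-s)\psi(s)$, which is acceptable. Otherwise $h$ has at most two roots. Consider the Gram matrix
$$
G(s,s')=\sum_{r\neq-s,-s'}e_p\big(h(s)\bar{(r+s)}-h(s')\bar{(r+s')}\big).
$$
Suppose that $\ell=s'-s\neq0$. Then $y=(r+s')\bar{(r+s)}$ runs over $\FF_p\setminus\{0,1\}$, and
$$
\bar{(r+s)}=\bar\ell(y-1),\qquad\bar{(r+s')}=\bar\ell(1-\bar y).
$$
The argument of $e_p$ becomes $\bar\ell\{h(s)y+h(s')\bar y-h(s)-h(s')\}$. By \eqref{eq:weil} we have $|G(s,s')|\leq2\sqrt p+1$, unless $h(s)=h(s')=0$.

Thus each row of $G$ has at most two entries for which this bound fails, and these have modulus at most $p$. The absolute row sums are $O(p^{3/2})$, and hence so is the largest eigenvalue of $G$. This proves the lemma.
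\end{proof}

For any $q\geq1$ we write $q=q_1q_2$, where $q_1$ is the product of the primes $p\nmid2\Delta$ that divide $q$ exactly once.

\begin{lemma}\label{l:matrix}
Let $\bc,\bv\in\ZZ^4$ and $k\in\ZZ$. Let $\phi,\psi:\ZZ/q\ZZ\to\CC$, and suppose that
\begin{equation}\label{eq:meanzero}
\sum_{l\bmod p}\phi(r+lq/p)=0
\end{equation}
for every $r$ and every prime $p\mid q$. Then
$$
\sum_{\substack{r,s\bmod q\\(r+s,q)=1}}\phi(r)\psi(s)S_q(r+s,\bc-s\bv)\,e_q\big(k\bar{(r+s)}\big)\ll q^3q_1^{-2/9}\|\phi\|\,\|\psi\|.
$$
\end{lemma}

\begin{proof}
Let $\nu$ run over the pairwise coprime moduli consisting of $q_2$ and the prime factors of $q_1$. We have $e_q(y)=\prod_\nu e_\nu(\lambda_\nu y)$, where $\lambda_\nu$ is the inverse of $q/\nu$ modulo $\nu$. By the Chinese remainder theorem, the matrix of our bilinear form is the tensor product of the $\nu\times\nu$ matrices
$$
M_\nu(r,s)=\mathbf 1_{(r+s,\nu)=1}\,S_\nu\big(\lambda_\nu(r+s),\lambda_\nu(\bc-s\bv)\big)\,e_\nu\big(\lambda_\nu k\bar{(r+s)}\big).
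$$
Hypothesis \eqref{eq:meanzero} places $\phi$ in $\CC^{q_2}\otimes\bigotimes_{p\mid q_1}V_p$, where $V_p\subset\CC^p$ is the space of functions with sum zero.

By \eqref{eq:gauss}, the form $M_{q_2}$ has norm $O(q_2^3)$. For $p\mid q_1$ and $r+s\neq0$, formula \eqref{eq:gaussp} gives
$$
M_p(r,s)=\Big(\frac\Delta p\Big)p^2e_p\big(h(s)\bar{(r+s)}\big),\qquad h(s)=\lambda_p\big\{k-Q(A^{-1}(\bc-s\bv))\big\}.
$$
Lemma \ref{l:prime} shows that $M_p$ has norm at most $Cp^{11/4}$ on $V_p\times\CC^p$, for an absolute constant $C$. Norms multiply under tensor products, and $\prod_{p\mid q_1}C\ll q_1^{1/36}$. The lemma follows.
\end{proof}

\section{Oscillatory integrals}\label{s:integrals}

We abbreviate $K=K(\eta)=1+|\eta|P^2$. The next bound is a standard one.

\begin{lemma}\label{l:integral}
We have
\begin{equation}\label{eq:I}
I(\eta,\bxi)\ll P^4K^{-2}\big(1+P\|\bxi\|/K\big)^{-5}.
\end{equation}
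If $q\leq P$ and $|\eta|\leq1/(qP)$, then uniformly in $\bxi\in\RR^4$ we have
\begin{equation}\label{eq:sumI}
\sum_{\bc\in\ZZ^4}|I(\eta,\bxi+\bc/q)|\ll P^4K^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
After rescaling, the integral is $P^4\int w(\x)e(\eta P^2Q(\x)-P\bxi\cdot\x)\dd\x$. For $\lambda\neq0$, the Fourier transform of $e(\lambda Q(\x))$ has constant modulus $|\Delta|^{-1/2}\lambda^{-2}$. Since the Fourier transform of $w$ is integrable, Parseval's formula and the trivial bound give $I(\eta,\bxi)\ll P^4K^{-2}$. If $P\|\bxi\|$ exceeds a large multiple of $K$, then seven integrations by parts give $I(\eta,\bxi)\ll P^4(P\|\bxi\|)^{-7}$. This proves \eqref{eq:I}. In the second part we have $P/K\geq q/2$, so \eqref{eq:sumI} follows on summing over $\bc$.
\end{proof}

We record two mean value estimates. The first comes from inserting \eqref{eq:gauss} and \eqref{eq:sumI} into \eqref{eq:poisson} on each Farey arc. Uniformly in $\bxi$, this gives
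\begin{equation}\label{eq:L1}
\int_0^1|T(\gamma,\bxi)|\dd\gamma\ll\sum_{q\leq P}\frac1q\int_\RR\frac{P^4}{K^2}\dd\eta\ll P^2L.
\end{equation}
The second will be used when $d$ is small.

\begin{lemma}\label{l:major}
We have $\Sigma_\fM(f,g)\ll dR^{11}\sup|\hat f|\,\sup|\hat g|$.
\end{lemma}

\begin{proof}
The measure of $\fM$ is $O(R^3P^{-2})$. It therefore suffices to prove that
\begin{equation}\label{eq:line}
\int_0^1|T(\gamma,\alpha d\bu)|\dd\alpha\ll dR^8P^2
\end{equation}
for $\gamma=a/q+\eta\in\fM$. By periodicity we may replace $\alpha d\bu$ by $\alpha\bu$. As $K\leq2R$, we see from \eqref{eq:poisson} and \eqref{eq:I} that
$$
T(\gamma,\alpha\bu)\ll P^4\sum_{\bc\in\ZZ^4}\big(1+P\|\alpha\bu+\bc/q\|/R\big)^{-5}.
$$
Group the vectors $\bc$ into classes modulo $\ZZ\bu$, and let $\bc^\perp$ be the projection of $\bc$ orthogonal to $\bu$. Summation over one class turns the integral over $[0,1]$ into $q$ times an integral over $\RR$. Hence the left side of \eqref{eq:line} is
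$$
\ll P^4\cdot\frac{qR}{P\|\bu\|}\sum_{\bc\in\ZZ^4/\ZZ\bu}\Big(1+\frac{P\|\bc^\perp\|}{qR}\Big)^{-4}.
$$
Since $\bu$ is primitive, any $\bc\notin\ZZ\bu$ satisfies $\|\bc^\perp\|=\|\bc\wedge\bu\|/\|\bu\|\geq1/\|\bu\|$. The points $\bc^\perp$ therefore form a three-dimensional lattice with spacing $\gg1/P$, and the last sum is $O((qR)^3)$. Now \eqref{eq:line} follows from $q\leq R$ and $\|\bu\|\asymp P/d$.
\end{proof}

\section{The minor arcs}\label{s:minor}

We can now prove Theorem \ref{t:minor}. For $q\leq P$ and $|\eta|\leq1/(qP)$, let
$$
U_q(\eta)=\sumstar_{\substack{a\bmod q\\ \text{\eqref{eq:farey} holds}}}\int_0^1\hat f\Big(\frac aq+\eta-\alpha\Big)\hat g(\alpha)e(\alpha n)\,T\Big(\frac aq+\eta,\alpha A\z\Big)\dd\alpha,
$$
and put $U_q(\eta)=0$ for larger $|\eta|$. Then
\begin{equation}\label{eq:split}
\Sigma(f,g)-\Sigma_\fM(f,g)=\sum_{R<q\leq P}\int_\RR U_q(\eta)\dd\eta+\sum_{q\leq R}\int_{|\eta|>R/P^2}U_q(\eta)\dd\eta.
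\end{equation}

Fix $q$ and $\eta$. We write $\alpha=\beta+s/q$, with $0\leq\beta<1/q$ and $s$ running modulo $q$, and we set $a\equiv r+s\bmod q$. Define
$$
\phi_\beta(r)=\hat f\Big(\frac rq+\eta-\beta\Big),\qquad\psi_\beta(s)=\hat g\Big(\beta+\frac sq\Big)e\Big(\Big(\beta+\frac sq\Big)n\Big).
$$
Every prime $p\mid q$ is at most $P$, so that
$$
\sum_{l\bmod p}\phi_\beta(r+lq/p)=p\sum_{p\mid m}f(m)e\Big(-\Big(\frac rq+\eta-\beta\Big)m\Big)=0.
$$
Thus $\phi_\beta$ satisfies \eqref{eq:meanzero}. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\int_0^{1/q}\|\phi_\beta\|^2\dd\beta=\|f\|^2,\qquad\int_0^{1/q}\|\psi_\beta\|^2\dd\beta=\|g\|^2.
\end{equation}

Next we apply \eqref{eq:complete}, together with \eqref{eq:poisson} for $\bxi=\beta A\z$ and $\bb=sA\z$. The point of this choice is that the oscillatory integrals do not involve $r$ or $s$. We obtain
$$
U_q(\eta)=q^{-4}\sum_{k\bmod q}b_k(q,\eta)\int_0^{1/q}\sum_{\bc\in\ZZ^4}I\Big(\eta,\beta A\z+\frac{\bc}{q}\Big)E(\beta,\bc,k)\dd\beta,
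$$
where
$$
E(\beta,\bc,k)=\sum_{\substack{r,s\bmod q\\(r+s,q)=1}}\phi_\beta(r)\psi_\beta(s)S_q(r+s,\bc-sA\z)\,e_q\big(k\bar{(r+s)}\big).
$$
We estimate $E$ by Lemma \ref{l:matrix} and sum over $\bc$ by \eqref{eq:sumI}. The Cauchy--Schwarz inequality and \eqref{eq:parseval} then yield
$$
U_q(\eta)\ll\frac{\log2q}{q\,q_1^{2/9}}\cdot\frac{P^4}{K^2}\,\|f\|\,\|g\|.
$$
Apart from a divisor of $2\Delta$, the integer $q_2$ is square-full. Consequently
$$
\sum_{q=1}^\infty q^{1/5}\,\frac{\log2q}{q\,q_1^{2/9}}=\sum_{q=1}^\infty\frac{\log2q}{q_1^{46/45}q_2^{4/5}}\ll1.
$$
The integral of $P^4K^{-2}$ is $O(P^2)$ over $\RR$ and $O(P^2/R)$ over $|\eta|>R/P^2$. Substituting these bounds into \eqref{eq:split} proves Theorem \ref{t:minor}.

\section{The asymptotic formula}\label{s:asymptotic}

In this section we prove Theorem \ref{t:asymptotic}, so that $d\ll L^B$. Choose $X\asymp P^2$ such that $|Q(\x)|$ and $|Q(\z-\x)|$ are at most $X$ whenever $w(\x/P)\neq0$. We regard all arithmetic functions as being restricted to $[-X,X]$, which has no effect on $\Sigma(f,g)$.

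\subsection{A model for the primes}

Following Heath-Brown \cite{HB}, we put
$$
\vartheta_Y(m)=\sum_{r\leq Y}\frac{\mu(r)}{\varphi(r)}c_r(m).
$$

\begin{lemma}\label{l:model}
Let $Y$ be a fixed positive power of $L$. Then $\|\vartheta_Y\|^2\ll XL$ and
$$
\sup|\hat\vartheta-\hat\vartheta_Y|\ll XL^4Y^{-1/2}.
$$
\end{lemma}

\begin{proof}
The first bound follows from the large sieve \cite[Thm.~7.7]{IK}. For the second, use Dirichlet's theorem to write $\alpha=a/q+\beta$, with $(a,q)=1$, $q\leq X/Y$ and $|\beta|\leq Y/(qX)$. We have
$$
\hat\vartheta_Y(\alpha)=\sum_{r\leq Y}\frac{\mu(r)}{\varphi(r)}\sumstar_{b\bmod r}\ \sum_{|m|\leq X}e\big((b/r-\alpha)m\big).
$$
The fractions $b/r$ are $Y^{-2}$-spaced modulo $1$. Any of them that differs from $a/q$ is at distance at least $1/(2qr)\geq Y/(2rX)$ from $\alpha$. Such fractions therefore contribute $O(XL/Y+Y^3)$ in total.

The fraction $a/q$ itself occurs only when $q\leq Y$. Its contribution is then $\hat\vartheta(\alpha)+O(X/Y)$, by the Siegel--Walfisz theorem \cite[Ch.~26]{dav}. When $q>Y$ we use Vinogradov's estimate \cite[Ch.~25]{dav} instead, which gives
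$$
\hat\vartheta(\alpha)\ll\big(Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\big)L^4\ll XL^4Y^{-1/2}.
$$
This covers both cases.
\end{proof}

\subsection{The error terms}

We take
$$
R=L^{5B+5},\qquad Y_1=(R^{11}L^{2B+4})^2,\qquad Y_2=(Y_1L^{B+5})^2.
$$
Let $f(m)=\vartheta(m)$ for $|m|>P$ and $f(m)=0$ otherwise. Applying \eqref{eq:L1} to a smooth majorant of $|w|$, we see that $Q(\x)$ takes any given value $O(P^2L)$ times on the support of $w(\x/P)$. Hence
$$
\Sigma(\vartheta,\vartheta)=\Sigma(f,\vartheta)+O(P^3L^2).
$$

Theorem \ref{t:minor} applies to $f$. Combining it with Lemmas \ref{l:major} and \ref{l:model}, we get
$$
\Sigma(f,\vartheta-\vartheta_{Y_1})\ll P^4LR^{-1/5}+dR^{11}P^4L^4Y_1^{-1/2}\ll P^4L^{-B}.
$$

It remains to replace $f$ by a model. Let $f_1=f-\vartheta_{Y_2}$. For any $\alpha\in\RR$ we have
$$
\sum_{\x}w(\x/P)f_1(Q(\x))\,e(\alpha Q(\z-\x))=e(\alpha n)\int_0^1\hat f_1(\gamma-\alpha)T(\gamma,\alpha A\z)\dd\gamma,
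$$
and this is $O(P^4L^5Y_2^{-1/2})$ by \eqref{eq:L1} and Lemma \ref{l:model}. Now $\vartheta_{Y_1}$ is a linear combination of additive characters, the moduli of whose coefficients add up to at most $Y_1$. Thus $\Sigma(f_1,\vartheta_{Y_1})\ll P^4L^{-B}$, and altogether
\begin{equation}\label{eq:replaced}
\Sigma(\vartheta,\vartheta)=\Sigma(\vartheta_{Y_2},\vartheta_{Y_1})+O(P^4L^{-B}).
\end{equation}

\subsection{The main term}

Define
$$
F(r,r')=\frac{\mu(r)\mu(r')}{\varphi(r)\varphi(r')}\cdot\frac1{(rr')^4}\sum_{\x\bmod rr'}c_r(Q(\x))\,c_{r'}(Q(\z-\x)).
$$
Splitting $\x$ into residue classes modulo $rr'$ gives
\begin{equation}\label{eq:modelcount}
\Sigma(\vartheta_{Y_2},\vartheta_{Y_1})=P^4\int_{\RR^4}w(\x)\dd\x\sum_{r\leq Y_2}\sum_{r'\leq Y_1}F(r,r')+O(P^3Y_2^4).
\end{equation}
The function $F$ is multiplicative in the pair $(r,r')$ and is supported on square-free arguments. By \eqref{eq:gauss} we have $F(p,1)=F(1,p)\ll p^{-2}$. Furthermore
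$$
F(p,p)=\frac1{(p-1)^2p^4}\sumstar_{a,b\bmod p}e_p(bn)\,S_p(a+b,-bA\z).
$$
The terms with $p\nmid a+b$ contribute $O(p^{-2})$, and the others vanish unless $p\mid d$. Since $d$ divides $\z\cdot A\z=2n$, we conclude that
\begin{equation}\label{eq:Fpp}
F(p,p)=\frac{\mathbf 1_{p\mid d}}{p-1}+O(p^{-2}).
\end{equation}
It follows that
$$
\sum_{r,r'\geq1}|F(r,r')|\operatorname{lcm}(r,r')^{1/2}\ll\prod_{p\mid d}\big(1+O(p^{-1/2})\big)\ll d.
$$
We may therefore extend the double sum in \eqref{eq:modelcount} to infinity, with error $O(dY_1^{-1/2})=O(L^{-B})$.

The identity
$$
1-\frac{c_p(m)}{p-1}=\frac p{p-1}\mathbf 1_{p\nmid m}
$$
shows that $1+F(p,1)+F(1,p)+F(p,p)$ is the density $\sigma_p$ of \eqref{eq:sigma}. The completed sum is thus $\fS(\z)$, and the asymptotic formula follows from \eqref{eq:replaced}. Finally, \eqref{eq:Fpp} gives $\sigma_p\geq1-O(p^{-2})$, while a non-zero $\sigma_p$ is at least $p^{-4}$. Hence $\fS(\z)\gg1$ if no factor vanishes. This proves Theorem \ref{t:asymptotic}.

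\section{Sums of two Hurwitz primes}\label{s:hurwitz}

We identify $\cO$ with $\ZZ^4$ by choosing a basis, and take $Q(\x)=|\x|^2$. Then $\x\cdot A\y$ is the reduced trace of $\x\y^*$, where $\y^*$ is the conjugate quaternion. We have $\Delta=4$ and $n=P^2$. We may assume that $\ve\leq\frac12$.

Suppose first that $d\leq L^{105}$. By compactness there is a finite set of non-zero weights $w\geq0$, depending only on $\ve$, one of which is supported within $\ve$ of $\z/(2P)$. Theorem~\ref{t:goldbach} then follows from Theorem \ref{t:asymptotic} and Remark \ref{r:local}. For the rest of the paper we take
$$
d>L^{105},\qquad R=L^{20}.
$$

Let $w(\x)=W(Q(\x))$, where $W\in C_c^\infty(\RR)$ is non-negative and equal to $1$ on $[0,1]$. Let $f$ be the restriction of $\vartheta$ to the interval
$$
\mathcal I=\big[(\tfrac14+\tfrac12\ve^2)n,\ (\tfrac14+\ve^2)n\big].
$$
If $Q(\x)$ and $Q(\z-\x)$ lie in $\mathcal I$, then $|\x-\frac12\z|\leq\ve P$ by the parallelogram law. So it is enough to prove that $\Sigma(f,f)\gg n^2/\log L$.

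We apply Theorem \ref{t:minor} and carry out the integration over $\alpha$ in $\Sigma_\fM(f,f)$. This gives
\begin{equation}\label{eq:physical}
\Sigma(f,f)=\sum_{(m,t)\in\mathcal B}f(m)f(m-dt+n)\rho(m,t)+O(n^2L^{-3}),
\end{equation}
where $\mathcal B$ is the set of integer points in $[1,n]\times[0,2n/d]$ and
\begin{align*}
\rho(m,t)&=\sum_{q\leq R}\ \sum_{\substack{\x\in\ZZ^4\\\bu\cdot\x=t}}c_q(Q(\x)-m)\Psi_m(\x),\\
\Psi_m(\x)&=w(\x/P)\int_{|\eta|\leq R/n}e\big(\eta(Q(\x)-m)\big)\dd\eta.
\end{align*}
We shall approximate $\rho$ on average by a product of non-negative local densities.

\subsection{The real density}

Put $m_t=d^2t^2/(4n)$ and
$$
J(m,t)=2\pi d\,W\Big(\frac mn\Big)\sqrt{\frac{\max\{m-m_t,0\}}{n}},
$$
so that $0\leq J\ll d$. We also define $\fS_R(m,t)=\sum_{q\leq R}A_q(m,t)$, where
$$
A_q(m,t)=q^{-3}\sum_{\substack{\x\bmod q\\\bu\cdot\x\equiv t\bmod q}}c_q(Q(\x)-m).
$$

\begin{lemma}\label{l:real}
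For $(m,t)\in\mathcal B$ we have
$$
\rho(m,t)=\fS_R(m,t)\big\{J(m,t)+O(dR^{-1/2})\big\}+O(R^5).
$$
If $m$ and $m-dt+n$ both lie in $\mathcal I$, then $J(m,t)\gg d$.
\end{lemma}

\begin{proof}
The lattice $\Lambda=\{\x\in\ZZ^4:\bu\cdot\x=0\}$ has covolume $\|\bu\|$. Its successive minima are at least $1$, so it has a basis of vectors of length $O(\|\bu\|)$. The integer points of the hyperplane $H=\{\bu\cdot\x=t\}$ form $q^3$ cosets of $q\Lambda$, one for each solution of $\bu\cdot\x\equiv t\bmod q$.

We have $\nabla\Psi_m\ll R^2P^{-3}$ and $q\|\bu\|\ll P$. The support of $\Psi_m$ meets $O(P^3q^{-3}\|\bu\|^{-1})$ cells of any one coset, each of diameter $O(q\|\bu\|)$. The sum of $\Psi_m$ over a coset is therefore $q^{-3}J_R+O(R^2q^{-2})$, where $J_R=\|\bu\|^{-1}\int_H\Psi_m$. Since $|c_q|\leq q$, we deduce that $\rho=\fS_RJ_R+O(R^5)$.

The measure used in $J_R$ is the quotient of $\mathrm d\x$ by $\mathrm dt$. Choose real coordinates with $Q=y_1^2+\dots+y_4^2$ and $\z=(P,0,0,0)$. Then $\mathrm d\x=2\,\mathrm d\y$, and $H$ is the hyperplane $y_1=dt/(2P)$. The measure becomes $(d/P)\,\mathrm dy_2\,\mathrm dy_3\,\mathrm dy_4$, and polar coordinates give
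$$
J_R=\int_{|\eta|\leq R/n}\int_\RR J(s,t)\,e(\eta(s-m))\dd s\dd\eta.
$$
The Fourier transform of $W(s)\max\{s-\sigma,0\}^{1/2}$ is $O((1+|\eta|)^{-3/2})$, uniformly in $\sigma\geq0$. Fourier inversion now shows that $J_R=J(m,t)+O(dR^{-1/2})$.

For the last assertion let $m'=m-dt+n$. If $m,m'\in\mathcal I$, then
$$
4n(m-m_t)=2n(m+m')-n^2-(m-m')^2\geq\ve^2n^2,
$$
as required.
\end{proof}

\subsection{The singular series}

Let $M$ be the least common multiple of the integers up to $R$. We compare $\fS_R$ with
$$
\fS^*(m,t)=\sum_{q\mid M}A_q(m,t)=\prod_{p^k\|M}\frac{N(p^k)}{p^{2k}}\geq0,
$$
where $N(p^k)$ counts the solutions of $\bu\cdot\x\equiv t$ and $Q(\x)\equiv m$ modulo $p^k$. Note that $A_q$ is multiplicative in $q$ and that $\sum_{j\leq k}A_{p^j}=p^{-2k}N(p^k)$.

\begin{lemma}\label{l:odd}
Let $p\nmid2m$. Then $|A_p|\leq1/p$, and $|A_{p^k}|\leq p^{-k/2}$ for $k\geq2$. Moreover $N(p^k)\geq(1-1/p)p^{2k}$ for all $k\geq1$.
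\end{lemma}

\begin{proof}
Let $\bv=A^{-1}\bu$, which is a primitive vector in $\ZZ_p^4$. If $p\nmid Q(\bv)$ then $\bv$ splits off orthogonally. On $\bu\cdot\x=t$ the form $Q$ is then a constant plus a unimodular ternary form. The Gauss sums of the latter have modulus $p^{3k/2}$, so $|A_{p^k}|\leq p^{-k/2}$. Modulo $p$, either there are $p^2\pm p$ solutions, all non-singular, or there are $p^2$ solutions, of which one is singular.

If $p\mid Q(\bv)$, we can choose coordinates modulo $p$ in which $\bu\cdot\x=x_1$ and $Q=x_1x_2+Q'(x_3,x_4)$, with $Q'$ non-singular. There are $p^2$ solutions if $p\nmid t$ and $p(p\pm1)$ otherwise. A singular solution would be a multiple of $\bv$, which is impossible as $p\nmid m$. Hensel's lemma now gives $A_{p^k}=0$ for $k\geq2$.

In both cases $|A_p|\leq1/p$ and there are at least $p^2-p$ non-singular solutions modulo $p$. Lifting these proves the last assertion.
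\end{proof}

At the prime $2$ we need solutions for which $Q(\x)$ and $Q(\z-\x)$ are congruent to a high power. This is where the structure of $\cO$ is used.

\begin{lemma}\label{l:two}
We have $d\mid n$. There is an odd integer $m_0$ such that $N(2^k)\geq2^{2k-15}$ for all $k\geq5$, whenever $m\equiv m_0$ and $t\equiv n/d$ modulo $32$.
\end{lemma}

\begin{proof}
The unit $\omega=\frac12(1+\mathrm i+\mathrm j+\mathrm k)$ has trace $1$, so $(\omega\z)\cdot A\z=n$. Hence $d\mid n$ and $\bu\cdot(\omega\z)=n/d$.

Let $2^l\|n$. Put $\y=2^{-l/2}\mathrm i\z$ if $l$ is even, and $\y=2^{-(l+1)/2}(\mathrm i+\mathrm j)\z$ if $l$ is odd. Then $Q(\y)$ is an odd integer and $\bu\cdot\y=0$. We have $\y\in\cO$, because $\cO\otimes\ZZ_2$ consists of all the $2$-adic quaternions with integral norm.

Consider $\x_0=\omega\z+j\y$, where $j\in\{0,2\}$ if $n$ is odd and $j\in\{1,3\}$ if $n$ is even. The elements of even norm form an ideal of $\cO$, so $Q(\x_0)$ is odd. The two values of $\x_0\cdot A\y$ differ by $4Q(\y)$. We choose $j$ so that $8\nmid\x_0\cdot A\y$, and set $m_0=Q(\x_0)$.

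There are $2^{3k-15}$ vectors $\x$ modulo $2^k$ with $\x\equiv\x_0\bmod32$ and $\bu\cdot\x\equiv t\bmod2^k$. For each of them, the polynomial $Q(\x+s\y)-m$ is divisible by $32$ at $s=0$, while its derivative is not divisible by $8$. By Hensel's lemma it has a root in $\ZZ_2$. These vectors lie in at least $2^{2k-15}$ cosets of the subgroup generated by $\y$, and we have found a solution in each such coset.
\end{proof}

The comparison between $\fS_R$ and $\fS^*$ is made in mean square, as is customary in ternary additive problems (cf.\ \cite[Ch.~8]{vaughan}).

\begin{lemma}\label{l:compare}
We have
$$
\sum_{(m,t)\in\mathcal B}|\fS_R(m,t)|\ll\frac{n^2}{d},\qquad
\sum_{\substack{(m,t)\in\mathcal B\\(m,M)=1}}|\fS^*(m,t)-\fS_R(m,t)|\ll\frac{n^2}{dR^{1/2}}.
$$
\end{lemma}

\begin{proof}
We can write
$$
A_q(m,t)=\sumstar_{a\bmod q}G_q(a,t)e_q(-am),\qquad G_q(a,t)=q^{-4}\sum_{b\bmod q}S_q(a,b\bu)e_q(-bt).
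$$
By \eqref{eq:gauss}, the mean of $|G_q(a,t)|^2$ over $t$ modulo $q$ is $O(q^{-3})$. Let $\mathcal Q$ be any set of integers in $[1,\sqrt P]$. We apply the large sieve in $m$ and then sum over $t$, whose range has length $2n/d\gg P$. This gives
\begin{equation}\label{eq:meansquare}
\sum_{(m,t)\in\mathcal B}\Big|\sum_{q\in\mathcal Q}A_q(m,t)\Big|^2\ll\frac{n^2}{d}\sum_{q\in\mathcal Q}q^{-2}.
\end{equation}
As $\#\mathcal B\ll n^2/d$, the first claim follows from the Cauchy--Schwarz inequality. In the same way, the divisors $q$ of $M$ with $R<q\leq\sqrt P$ contribute acceptably to the second.

For the remaining divisors we use Rankin's trick, with $\sigma=1/\log R$. Every prime power $p^k\mid M$ has $p^{k\sigma}\leq e$. If $(m,M)=1$, then Lemma \ref{l:odd} and the trivial bound $|A_{2^k}|\leq2^k$ give
$$
\sum_{\substack{q\mid M\\q>\sqrt P}}|A_q|\ll P^{-\sigma/2}R\prod_{p\leq R}\Big(1+O\Big(\frac1p\Big)\Big)\ll R^2\exp\Big(-\frac L{40\log L}\Big).
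$$
This is $O(R^{-1/2})$, which completes the proof.
\end{proof}

\subsection{Conclusion of the proof}

On the support of $f$ we have $(m,M)=1$ and $f(m)\ll L$. We insert Lemmas \ref{l:real} and \ref{l:compare} into \eqref{eq:physical}. The new error terms total $O(n^2L^2(R^5/d+R^{-1/2}))$, and so
$$
\Sigma(f,f)=\sum_{(m,t)\in\mathcal B}f(m)f(m-dt+n)\,\fS^*(m,t)J(m,t)+O(n^2L^{-3}).
$$
Every summand is non-negative. We keep only those with $m\equiv m_0$ and $t\equiv n/d$ modulo $32$. In terms of $m'=m-dt+n$, the second condition reads $m'\equiv m\bmod32d$. For these summands, Lemmas \ref{l:real}--\ref{l:two} show that
$$
\fS^*(m,t)J(m,t)\gg d\prod_{p\leq R}\Big(1-\frac1p\Big)\gg\frac d{\log L}
$$
whenever $f(m)f(m')\neq0$.

There are $d$ classes $a$ modulo $32d$ with $a\equiv m_0\bmod32$. By the Cauchy--Schwarz inequality and the prime number theorem for the modulus $32$, we have
$$
\sum_{\substack{a\bmod32d\\a\equiv m_0\bmod32}}\Big(\sum_{m\equiv a\bmod32d}f(m)\Big)^2\geq\frac1d\Big(\sum_{m\equiv m_0\bmod32}f(m)\Big)^2\gg\frac{n^2}d.
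$$
Hence $\Sigma(f,f)\gg n^2/\log L$. Each representation is counted with weight $O(L^2)$, and Theorem \ref{t:goldbach} follows.

\begin{thebibliography}{99}

\bibitem{dav} H. Davenport, \emph{Multiplicative number theory}. 3rd ed., Springer, 2000.

\bibitem{HB} D.R. Heath-Brown, The ternary Goldbach problem. \emph{Rev. Mat. Iberoamericana} \textbf{1} (1985), 45--59.

\bibitem{HBP} D.R. Heath-Brown and L.B. Pierce, Simultaneous integer values of pairs of quadratic forms. \emph{J. reine angew. Math.} \textbf{727} (2017), 85--143.

\bibitem{HJ} C.A. Holben and J.H. Jordan, The twin prime problem and Goldbach's conjecture in the Gaussian integers. \emph{Fibonacci Quart.} \textbf{6} (1968), 81--85.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}. Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{kloosterman} H.D. Kloosterman, On the representation of numbers in the form $ax^2+by^2+cz^2+dt^2$. \emph{Acta Math.} \textbf{49} (1926), 407--464.

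\bibitem{knill} O. Knill, Goldbach for Gaussian, Hurwitz, Octavian and Eisenstein primes. Preprint, 2016. (arXiv:1606.05958)

\bibitem{LMV} J. Li, S.L. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms. Preprint, 2024. (arXiv:2411.11355)

\bibitem{magyar} \'A. Magyar, On the distribution of lattice points on spheres and level surfaces of polynomials. \emph{J. Number Theory} \textbf{122} (2007), 69--83.

\bibitem{mitsui} T. Mitsui, On the Goldbach problem in an algebraic number field I, II. \emph{J. Math. Soc. Japan} \textbf{12} (1960), 290--372.

\bibitem{vas} L.N. Vaserstein, Noncommutative number theory. \emph{Contemp. Math.} \textbf{83} (1989), 445--449.

\bibitem{vaughan} R.C. Vaughan, \emph{The Hardy--Littlewood method}. 2nd ed., Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
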